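\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\bE}{\mathbb E}
\newcommand{\bU}{\mathbb U}
\newcommand{\bG}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
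\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}

\title[Entropy of Quantum Automorphism Group Factors]{The $1$-Bounded Entropy of Quantum Automorphism Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the II$_1$-factor of the quantum automorphism group of an $N$-dimensional C$^*$-algebra $B$ has $1$-bounded entropy $N/2-\log N-1+o(1)$.
Hence this factor remembers $\dim B$ once the dimension is large.
In particular, the factors of the quantum permutation groups $S_N^+$ are pairwise non-isomorphic for all sufficiently large $N$.
\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be a C$^*$-algebra of finite dimension $N$.
Wang's \emph{quantum automorphism group} $\Aut^+(B)$ \cite{Wan} is the largest compact quantum group that acts on $B$ and preserves the Plancherel trace.
The basic example is the quantum permutation group $S_N^+=\Aut^+(\mathbb C^N)$.
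The number $N$ classifies these quantum groups up to monoidal equivalence \cite{DV}.
For $N\ge 8$ the von Neumann algebra $L^\infty(\Aut^+(B))$ is a II$_1$-factor, and whatever $B$ is, it is solid, weakly amenable, and has the Haagerup property \cite{Bra,DFY}.

Brannan, Elzinga, Harris and Yamashita \cite{BEHY} asked to what extent these operator algebras depend on $B$.
They showed that two of them with the same $N$ become isomorphic after finite crossed products and matrix amplifications.
They deduced that the factors are Connes embeddable, and that they are strongly $1$-bounded in the sense of Jung \cite{Jun1} when $N\geq9$ is a square.
This leaves open whether different values of $N$ give different factors.
The reduced C$^*$-algebras of the $S_N^+$ are distinguished by $K$-theory \cite{Vgt}.
The same is true for the free groups, however, and an isomorphism between their factors has been announced in \cite{OAI}.

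We settle the question for large $N$ by computing Hayes' \emph{$1$-bounded entropy} $h$ \cite{Hay}.
This invariant is the exponential growth rate of the number of matricial microstates up to unitary conjugacy, and $h<\infty$ is equivalent to strong $1$-boundedness.

\begin{theoremAlph}[Theorem \ref{thm:entropy}]\label{A}
As $N=\dim B$ tends to infinity, we have, uniformly in $B$,
\[
h\bigl(L^\infty(\Aut^+(B))\bigr)=\frac N2-\log N-1+o(1).
\]
\end{theoremAlph}

The existence of a von Neumann algebra with $0<h<\infty$ was raised as a problem by Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJK}, who proved that
\begin{equation}\label{eq:amp}
h(M^t)=t^{-2}h(M)
\end{equation}
for all II$_1$-factors $M$ and all $t>0$.
Theorem \ref{A} has the following consequence.

\begin{theoremAlph}[Corollary \ref{cor:noniso}]\label{B}
There is an $N_0$ with the following property.
If $\dim B\ge N_0$, and $B'$ is any finite-dimensional C$^*$-algebra with $L^\infty(\Aut^+(B'))\cong L^\infty(\Aut^+(B))$, then $\dim B'=\dim B$.
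Moreover, $L^\infty(\Aut^+(B))$ has trivial fundamental group.
In particular, the factors $L^\infty(S_N^+)$ with $N\ge N_0$ are pairwise non-isomorphic.
\end{theoremAlph}

We do not make $N_0$ explicit, and we do not decide whether $\dim B$ is a complete invariant.
The terms in Theorem \ref{A} agree with the expansion of $\frac12\int_4^N\sqrt{1-4/x}\,dx$.
We expect this to be the exact entropy, but we do not prove it.

The microstates of $L^\infty(\Aut^+(B))$ are approximate biunitary connections in the sense of Ocneanu (see \cite{EK}).
They are block unitary matrices $V$ that nearly agree with a certain entrywise adjoint $\bar V$.
We count them through the matrix model with energy $\|V-\bar V\|_2^2$, restricted to laws with Temperley--Lieb symmetry.
The leading order of its free energy accounts for the term $N/2$.
To separate $N$ from $N+1$ we need the next order as well, down to very low temperature.
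The potential is not convex, so we determine the energy by testing the maximality of a free Gibbs law against explicit vector fields built from Jones--Wenzl projections.

These vector fields follow the orbits of a unitary $\Theta$.
For $V=\bar V$ it is a form of Vergnioux's edge reversing operator \cite{Ver}, whose shift structure was used by Brannan and Vergnioux \cite{BV} to prove that $L^\infty(O_n^+)$ is strongly $1$-bounded.
We also use Voiculescu's change of variables for free entropy \cite{Voi1}, as applied to Gibbs laws in \cite{JLS}, random matrices on graphs as in \cite{GJS}, and Jung's iteration of covering estimates \cite{Jun2,HJK}.

\subsection{Outline of the Paper}
In Section \ref{sec:pre} we describe the microstates in terms of a graph.
Section \ref{sec:JW} constructs the test fields.
The matrix model is solved to first order in Section \ref{sec:model} and to second order in Section \ref{sec:second}.
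In Section \ref{sec:round} we correct approximate connections to exact ones.
Section \ref{sec:count} converts volumes into covering numbers and proves Theorems \ref{A} and \ref{B}.

\section{Preliminaries}\label{sec:pre}

Throughout, $B=\bigoplus_r M_{n_r}$ has large dimension $N$, and we put $\delta=\sqrt N$ and $q=1/\delta$.
The letters $C,c$ denote positive constants that do not depend on $B$.
Inner products are linear on the right.

\subsection{Tensors on a graph}
Consider the graph in which a vertex $0$ is joined by $n_r$ edges to a vertex $r$, for each block of $B$.
The vector $\mu_0=1$, $\mu_r=n_r/\delta$ is an eigenvector with eigenvalue $\delta$.
A path $e$ runs from $e_0$ to $e_1$, and $\bar e$ is its reverse.
The Temperley--Lieb category $\TL$ with loop value $\delta$ acts on paths through the cup $t=\sum_e(\mu_{e_1}/\mu_{e_0})^{1/2}e\bar e$, the sum being over oriented edges.
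Let $p_j$ be the Jones--Wenzl projections, $d_j=\Tr p_j$, and $c_j=d_{j-1}/d_j\le 2q$.
We have $d_{j+1}+d_{j-1}=\delta d_j$, $d_{j+1}d_{j-1}=d_j^2-1$, and Wenzl's formula \cite{Wen}
\begin{equation}\label{eq:wenzl}
1\ot p_j-p_{j+1}=c_j(1\ot p_j)\,tt^*(1\ot p_j).
\end{equation}
Here and below, an operator with too few strands acts on the leftmost ones.

Let $(M,\tau)$ be a von Neumann algebra with a finite trace and a partition of unity $(1_{vw})$, indexed by the pairs $(0,0)$ and $(r,s)$, such that $\tau(1_{vw})=\mu_v\mu_w$.
Let $E$ be the conditional expectation onto the span $\mathcal D$ of these projections.

\begin{definition}
An \emph{$(a,b)$-tensor} is a family $X=(x_{ef})$ with $x_{ef}\in 1_{e_0f_0}M1_{e_1f_1}$.
Its rows $e$ are the paths of length $a$, and its columns $f$ are the paths of length $b$.
Concatenating paths and multiplying entries defines $X\ot Y$.
We put
\[
\langle X,Y\rangle=\frac12\sum_{e,f}\mu_{e_1}\mu_{f_0}\tau(x_{ef}^*y_{ef}),\qquad |X|^2=\langle X,X\rangle,\qquad
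\bar x_{ef}=\Bigl(\frac{\mu_{e_0}\mu_{f_1}}{\mu_{e_1}\mu_{f_0}}\Bigr)^{1/2}x_{\bar e\bar f}^*.
\]
\end{definition}

For fixed $(e_1,f_0)$ the entries of a tensor form a rectangular block.
Adjoints, products and the operator norm $\|\cdot\|$ are taken blockwise.
The identities we need belong to the usual graphical calculus.
They can be checked by pretending that indices run from $1$ to $\delta$, that $t=\sum e_i\ot e_i$, and that $\bar x_{ij}=x_{ij}^*$.

We call a $(1,1)$-tensor a \emph{matrix}.
For matrices we write $X^t=\bar X^*$ and $X^-=X-\bar X$, and we use the normalized inner product $(X,Y)=q\langle X,Y\rangle=\tr(X^*Y)=\tr(YX^*)$, with norm $\|\cdot\|_2$.
Sums of products $XY^*$ are \emph{row operators}.
We write $\bE$ for the normalized partial trace onto $(0,0)$-tensors, so that $\bE(XY^*)=q\,t^*(X\ot\bar Y)t$ and $\bE(X^*Y)=q\,t^*(\bar X\ot Y)t$.
It satisfies the Pimsner--Popa inequality $x\le N\bE x$ for $x\geq0$.
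For matrices $X,Y$ and tensors $Z,Z'$,
\begin{equation}\label{eq:rules}
\langle X\ot Z,Y\ot Z'\rangle=\delta\langle Z,\bE(X^*Y)Z'\rangle,\qquad
\langle t^*(X\ot Z),t^*(Y\ot Z')\rangle=\langle Z,\bar XY^tZ'\rangle.
\end{equation}
A unitary matrix $V$ satisfies $t^*(\bar V\ot V)=t^*$, $(V\ot\bar V)t=t$ and $\bE(\bar V^*\bar V)=\bE(\bar V\bar V^*)=1$.
In particular $\|\bar V\|\le\delta$.
A \emph{connection} is a unitary matrix $U$ with $\bar U=U$.

\subsection{Planar laws}

\begin{definition}
A family of matrices is \emph{planar} if, for every word $X_1,\dots,X_n$ in its members and their conjugates, $E(X_1\ot\dots\ot X_n)$ is a linear combination of the $\pi\sigma^*$ with $\pi,\sigma\in\TL(0,n)$.
A \emph{polynomial} in the family is a sum of tensors $x(X_1\ot\dots\ot X_n)x'$ with $x,x'\in\TL$.
\end{definition}

Planarity is preserved by limits in law and by adjoining polynomial matrices.
By the moment-cumulant formula, it is also preserved by free products over $\mathcal D$.
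Until Section \ref{sec:count}, all tensors are limits of polynomials in a planar family.

A tensor has \emph{row spin} $a$ if it is a sum of tensors $xp_aX$ with $x\in\TL$.
Column spin is defined likewise.
By Schur's lemma, the entries of tensors with different spins are orthogonal.
If $X=p_aXp_b$ and $Y=p_aYp_b$, then the Gram matrix of their entries is $\langle X,Y\rangle(d_ad_b)^{-1}p_a\ot p_b$.
We refer to these facts as the \emph{orthogonality relations}.
Also, if $X=fX$ for a projection $f\in\TL$, then for any row operator $x$,
\begin{equation}\label{eq:flat}
|xX|^2\le\|X\|^2\,\|x\|_2^2\Tr f.
\end{equation}

\begin{proposition}\label{prop:haar}
There is a unique planar law of a connection $U$, and $1_{00}W^*(U,\mathcal D)1_{00}\cong L^\infty(\Aut^+(B))$.
\end{proposition}

\begin{proof}
The tensor $U^{\ot n}$ fixes $\TL(0,n)$, so planarity forces $E(U^{\ot n})$ to be the projection onto this space.
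For existence, let $\alpha_r\colon B\to M_{n_r}\ot L^\infty(\Aut^+(B))$ be the components of the coaction.
By ergodicity, $\alpha_r(e^s_{11})$ has trace $\mu_r\mu_s$.
In a suitable amplification, take $1_{00}=1$ and $1_{rs}$ equivalent to $\alpha_r(e_{11}^s)$.
Choose unitaries $\bigoplus_s\mathbb C^{n_s}\ot1_{rs}\to\mathbb C^{n_r}\ot1_{00}$ implementing the $\alpha_r$.
These are half of the blocks of $U$, and we define the others by $\bar U=U$.
The latter are isometric because the coaction preserves the Plancherel trace, so they are unitary.
At $(0,0)$, the tensor $U\ot U$ is the matrix of the coaction in the basis of normalized matrix units, and its entries generate the corner.
The invariant vectors of its tensor powers are the Temperley--Lieb vectors \cite{Ban}.
This gives the required moments at $(0,0)$, and traciality gives them at the other pairs.
\end{proof}

\subsection{Microstates}
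For $k\in N\mathbb N$, take for $M$ a matrix algebra in which $1_{vw}$ has rank $k\mu_v\mu_w$.
The unitary matrices form a product $\bU_k$ of unitary groups, of dimension $D=2Nk^2$.
The group $\bG_k$ of unitary $(0,0)$-tensors has dimension $q^2D$ and acts on $\bU_k$ by conjugation.
Both carry their Haar probability measures, denoted by $\operatorname{vol}$.
Let $\Gamma_k(\mathcal O)$ be the set of $V\in\bU_k$ whose law lies in $\mathcal O$.
Let $\cK_r(\Omega)$ be the least number of $\|\cdot\|_2$-balls of radius $r$ whose $\bG_k$-orbits cover $\Omega$.
With $\mathcal O$ running over the neighbourhoods of the law in Proposition \ref{prop:haar}, put
\[
h_*(r)=\inf_{\mathcal O}\limsup_k D^{-1}\log\cK_r(\Gamma_k(\mathcal O)),\qquad h_*=\sup_{r>0}h_*(r).
\]
The entropy of $W^*(U,\mathcal D)$ is defined by the same formula, using all microstates and normalizing by the square of their size \cite{Hay,HJK}.
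After changing the size by a bounded amount, any microstate is close to one with exact projections $1_{vw}$ and an exact unitary.
Two such microstates that are nearly conjugate are nearly conjugate under $\bG_k$.
So \eqref{eq:amp} gives
\begin{equation}\label{eq:hstar}
h(L^\infty(\Aut^+(B)))=2Nh_*.
\end{equation}

We write $S$ for the limit of a standard Gaussian matrix with $\|S\|_2=1$.
It is \emph{real} if $\bar S=S$, \emph{imaginary} if $\bar S=-S$, and \emph{circular} if there is no constraint.
It is planar, it is free over $\mathcal D$ from all previous variables \cite{Voi2}, and $\|S\|\le3$.
Taking polar parts shows that the limit law of Haar measure on $\bU_k$ is planar.
A \emph{field} is a polynomial matrix that is linear in $S$, so that each of its terms has a \emph{left word} and a \emph{right word}.

For an operator $T$ on matrices given by a polynomial formula, $\Sp T$ is the limit of its normalized trace.
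Thus $\Sp T=(S,TS)$ for circular $S$.
Schatten norms of operators refer to $\Sp$.

\section{Jones--Wenzl Fields}\label{sec:JW}

Let $V$ be a planar unitary matrix. We put
\[
F=V^-,\quad \eps=\tfrac12\|F\|_2^2=1-\rho,\quad G=FV^*=Q+iA,\quad G'=V^*F=Q'+iA',
\]
with $Q,A,Q',A'$ self-adjoint. Expanding the products gives
\[
\bE G=\bE G',\qquad \cE:=\bE(F^*F)=\bE(FF^*)=2\bE Q\le4.
\]
Let $\alpha$ be a number with $\bE(A^2),\bE(A'^2)\le\alpha$.
Then the partial traces of $G^*G$, $G'G'^*$, $Q^2$ and $Q'^2$ are all at most $2\cE+8\alpha$.

The reflection $RX=-VX^*V$ fixes the tangent vectors $\xi=iHV$, where $H$ is a self-adjoint row operator.
The operator
\[
\Theta X=R\bar X=-VX^tV=-(1\ot t^*)(V\ot X\ot V)(t\ot1)
\]
is unitary for $\|\cdot\|_2$.
Reversing products and exchanging rows with columns is a symmetry of the whole setting, which we call the \emph{mirror}.
It exchanges $Q$ and $Q'$, and a prime will denote a mirror image.

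\subsection{Words}
Fix a positive $(0,0)$-tensor $y$ with $\tr y^2=1$, called the \emph{weight}.
With $p=p_{j+1}$, define
\begin{gather*}
W_j=p_jV^{\ot j}p_j\ot y,\qquad T_j=V\ot W_j,\qquad K_j=(1-p)T_jp,\qquad L_j=pT_j(1-p),\\
J_j=t^*T_jp,\qquad I_j=pT_jt.
\end{gather*}
Thus $T_jp=W_{j+1}+K_j$ and $pT_j=W_{j+1}+L_j$. We take $J_0=I_0=0$. We also set
\[
w_j=\frac{|W_j|^2}{d_j},\quad k_j=\frac{|K_j|^2}{d_{j+1}},\quad g_j=\frac{\langle W_j,\cE W_j\rangle}{d_j},\quad b_j=\frac{\langle T_jp,QT_jp\rangle}{d_{j+1}},\quad u_j=\alpha+\sum_{i\le j}2^{i-j}g_i.
\]
Taking the partial trace of $p$ gives $|T_jp|^2=d_{j+1}w_j$, so $w_{j+1}=w_j-k_j$.

\begin{lemma}\label{lem:words}
We have $|J_j|^2+|I_j|^2+|G^*W_j|^2\le Cd_ju_j$ for $j\geq1$, and
\[
k_j\le Cq^2u_j,\qquad |b_j-g_j/2|\le Cqu_j.
\]
If $y=1$, then $u_j$ can be replaced by $\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:wenzl} we have $K_j=c_j(1\ot p_j)tJ_j$, $|K_j|^2=c_j|J_j|^2$ and $|L_j|^2=c_j|I_j|^2$.
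Substitute $W_j=T_{j-1}p_j-K_{j-1}=p_jT_{j-1}-L_{j-1}$ and straighten a zigzag.
For any matrix $Y$, this gives
\begin{align}
t^*(Y\ot W_j)&=\bigl(t^*(Y\ot V)\ot W_{j-1}\bigr)(1\ot p_j)-c_{j-1}p_{j-1}(Y\ot J_{j-1}),\label{eq:recJ}\\
T_jt&=(1\ot p_j)\bigl((t-G^*t)\ot W_{j-1}\bigr)-c_{j-1}(V\ot I_{j-1})p_{j-1}.\label{eq:recI}
\end{align}
For $Y\in\{V,\bar V,F\}$, the last terms have norms at most $C\sqrt q\,|J_{j-1}|$ and $C\sqrt q\,|I_{j-1}|$.
The projection $p$ kills the first term of \eqref{eq:recJ} when $Y=\bar V$, and it kills $t\ot W_{j-1}$.
By \eqref{eq:rules}, both $t^*(F\ot V)\ot W_{j-1}$ and $G^*t\ot W_{j-1}$ have square norm at most $Cd_j(g_{j-1}+\alpha)$.
For $y=1$ this bound can be replaced by $Cd_j\eps$.
So $x_j=(|J_j|+|I_j|)/\sqrt{d_j}$ satisfies $x_j\le C\sqrt{g_{j-1}+\alpha}+Cqx_{j-1}$.
Since $|G^*W_j|=|t^*(F\ot W_j)|$, the first two estimates follow.

For $X=p_jXp_j$, the formulas \eqref{eq:wenzl} and \eqref{eq:rules}, together with $\bar VF^t=GG^*-G^*$, give
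\begin{equation}\label{eq:ward}
\langle pT_j,F\ot X\rangle=\delta\langle W_j,\bE(G)X\rangle+c_j\langle W_j,(G^*-GG^*)X\rangle.
\end{equation}
We have $\langle W_j,QW_j\rangle=d_j(b_{j-1}+O(qu_j))$, because $\|Q\|\le2\delta$ and $|QT_{j-1}|^2\le Cd_ju_j$.
Take $X=W_j$ in \eqref{eq:ward} and use $T_jp=pT_j+K_j-L_j$. We obtain
\begin{equation}\label{eq:recb}
b_j=\frac{g_j}2+\frac{d_{j-1}}{d_{j+1}}\Bigl(\frac{g_j}2+b_{j-1}-\frac{|G^*W_j|^2}{d_j}+O(qu_j)\Bigr)+\frac{\Re\langle K_j-L_j,GT_j\rangle}{d_{j+1}}.
\end{equation}
The last term is $O(qu_j)$, as $|GT_j|^2=\delta d_jg_j$.
Induction from $b_0=g_0/2$ completes the proof.
\end{proof}

\subsection{Fields}
Let $t_j$ consist of $j$ nested cups, and put
\[
\ell_j=1\ot t_j,\qquad \ell_j'=t_j\ot1,\qquad \tilde\ell_j=(p_{j+1}\ot1_j)\ell_j,\qquad\tilde\ell'_j=(1_j\ot p_{j+1})\ell'_j.
\]
Then $\Theta^jS=(-1)^j\ell_j^*(V^{\ot j}\ot S\ot V^{\ot j})\ell'_j$. We define
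\[
Z_j=(-1)^j\frac{\delta d_j}{d_{j+1}}\tilde\ell_j^{\,*}(W_j\ot S\ot W_j')\tilde\ell_j',\qquad
[X,X']=(-1)^{j+1}\frac{\delta d_j}{d_{j+1}}\ell_{j+1}^*(X\ot S\ot X')\ell'_{j+1},
\]
where $X=(1\ot p_j)Xp$ and $X'=pX'(p_j\ot1)$.
Freeness and Schur's lemma give
\begin{equation}\label{eq:bracket}
([X,X'],[Y,Y'])=d_{j+1}^{-2}\langle X,Y\rangle\langle X',Y'\rangle.
\end{equation}
Sliding the projections along the cups shows that $\Theta Z_j=[T_jp,pT_j']$. We write this as
\[
\Theta Z_j=Z_{j+1}-z_j+e_j,\quad\text{where}\quad z_j=Z_{j+1}-[W_{j+1},W'_{j+1}]
\]
and $e_j=[K_j,W'_{j+1}]+[W_{j+1},K_j']+[K_j,K_j']$.
The row and column spins of $K_j$ are $(j-1,j+1)$, and those of $K_j'$ are $(j+1,j-1)$.
So the $e_j$ and $\bar e_j$ are orthogonal to each other, to all $Z_i$ and $z_i$, and to the conjugates of these.
The fields $Z_j,z_{j-1}$ and their conjugates have all four spins equal to $j$.

\begin{lemma}\label{lem:fields}
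\begin{enumerate}
\item $\|Z_j\|_2^2=w_jw_j'$, $\|e_j\|_2^2=w_jw_j'-w_{j+1}w'_{j+1}$, and $\|z_j\|_2\le C/d_{j+1}$.
\item $(Z_j,\bar Z_j)$, $(Z_j,z_{j-1})$ and $(\bar Z_j,z_{j-1})$ are $O(d_j^{-2})$.
\item If $S$ is real, then $\|z_j^-\|_2^2\le(Cq^2)^{j+1}\|\cE\|$. For $y=1$ one can replace $\|\cE\|$ by $\eps$.
\item If $y=1$, then $\Theta Z_j-Z_{j+1}=hV+Vh'+O(q^2)$ in $\|\cdot\|_2$, where $h,h'$ are $(0,0)$-tensors that are linear in $S$ and have $\|\cdot\|_2$-norm $O(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The morphisms from one strand to $p_j\ot1\ot p_j$ are spanned by the projections $\hat\ell,\hat\ell'$ of $\ell_j,\ell_j'$.
Both have square norm $d_j^2/d_{j-1}$.
The vector $\tilde\ell_j$ is the component of $\hat\ell$ orthogonal to $\hat\ell'$, and it has square norm $d_{j+1}$.
Hence $\tilde\ell_j=\hat\ell\pm\hat\ell'/d_j$, and symmetrically for $\tilde\ell'_j$.
The orthogonality relations now give (1) and (2).
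As $d_j^2/(d_{j+1}d_{j-1})=(1-d_j^{-2})^{-1}$, the expansion of $z_{j-1}$ is symmetric in $\hat\ell$ and $\hat\ell'$.
So for real $S$, conjugating $z_{j-1}$ amounts to replacing $V$ by $\bar V$.
Telescoping with \eqref{eq:rules} gives $|(V^{\ot j}-\bar V^{\ot j})\ot y|^2\le j^2\delta^j\|\cE\|$, with $2\eps$ in place of $\|\cE\|$ if $y=1$.
This proves (3).

For (4), note that $z_j=O(q^2)$ for $j\ge1$, that $[K_j,K_j']=O(q^2)$, and that
\begin{equation}\label{eq:z0}
z_0=\bE(VS^t)V+V\bE(S^tV)+O(q^2).
\end{equation}
In $[K_j,pT_j']$, the cup in $K_j=c_j(1\ot p_j)tJ_j$ attaches the open row to the last letter $V$, and $p$ absorbs $p_j$.
If we drop $p$, the field has the form $hV$.
Since $|(1-p)T_j'|^2\le d_{j-1}$, the orthogonality relations for $J_j$ show that this changes the field by $O(q\sqrt{k_j})$.
The mirror term is treated in the same way.
\end{proof}

For a finitely supported real sequence $(a_j)$, consider the tangent vector
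\begin{equation}\label{eq:xi}
\xi=iHV=(1+R)\zeta,\qquad \zeta=\sum_{j\geq0}a_j\Theta Z_j.
\end{equation}
Here $iH=X-X^*$ with $X=\zeta V^*$.
The $j$-th term of $X$ has left and right column spins $(j+1,j)$, and multiplication by $Q$ does not change column spins.
Therefore $\|H\|_2^2=2\|\zeta\|_2^2$, and
\begin{gather}
\tr(QH^2)=(\zeta,Q\zeta+\zeta Q')=\sum a_j^2(b_jw_j'+w_jb_j'),\label{eq:pot}\\
\xi^-=\Bigl(\eta+\sum a_je_j\Bigr)^-,\qquad\eta=-a_0Z_0+\sum\bigl((a_j-a_{j+1})Z_{j+1}-a_jz_j\bigr).\label{eq:kin}
\end{gather}
For any tangent vector $\xi=iHV$, we have
\begin{equation}\label{eq:taylor}
\eps(e^{isH}V)=\eps+2s\tr(AH)+s^2\mathfrak e(H)+O(s^3),\qquad\mathfrak e(H)=\tfrac12\|\xi^-\|_2^2-\tr(QH^2).
\end{equation}

\section{The Matrix Model}\label{sec:model}

For a law $\nu$ of a unitary matrix, put $\chi(\nu)=\inf_{\mathcal O\ni\nu}\limsup_kD^{-1}\log\operatorname{vol}\Gamma_k(\mathcal O)$. Define
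\[
\cP(\beta)=\max\{\chi(\nu)-\beta\eps(\nu)/2\mid\nu\text{ planar}\}.
\]
The maximum exists because $\chi$ is upper semicontinuous.
The function $\cP$ is convex, $\cP(0)=0$, and $-\eps/2$ is a subgradient for every maximizer.
In this section and the next, $V$ is a maximizer at some $\beta>0$.
Comparing $V$ with $iV$ shows that $\rho\ge0$.
We write $dH(Y)$ for the derivative of $H$ in the direction $iYV$.

\subsection{Variations}
The second assertion below is a form of the Bochner and Cram\'er--Rao inequalities.

\begin{lemma}\label{lem:var}
If $H$ is a self-adjoint polynomial in $V$, then
\begin{equation}\label{eq:SD}
\beta\tr(AH)=\Sp dH.
\end{equation}
If $\xi=iHV$ is a tangent field and $Y$ is a polynomial matrix in $V$, then
\begin{equation}\label{eq:CR}
\mathfrak b(H):=\cJ(H)+\beta\mathfrak e(H)\ge2\Re(S,\partial_\xi Y)-\|Y\|_2^2,
\end{equation}
where $\cJ(H)=\Sp((dH+i\ad H)dH)$. For circular $S$ we only take $Y=0$.
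\end{lemma}

\begin{proof}
For small $s$ and bounded $S$, the map $V\mapsto V_s=e^{isH}V$ is injective on $\bU_k$.
Up to an isometry, its derivative is $1+s\int_0^1e^{-ius\ad H}du\,dH$.
So $D^{-1}$ times its log-Jacobian is a convergent series of trace polynomials, beginning with $s\Sp dH-s^2\cJ(H)/2$.
The law of $V_s$ is planar, and maximality together with \eqref{eq:taylor} gives \eqref{eq:SD}.

For \eqref{eq:CR}, we may project $Y$ so that it is real or imaginary like $S$.
Apply the map $(V,S)\mapsto(V_s,S-sY(V_s))$ to the joint microstates, with Gaussian measure in $S$.
The measure of the image is at most the Haar measure of its first projection.
Terms that are odd in $S$ vanish, so
\[
\chi(V_s)\ge\chi(V)-\tfrac{s^2}2\bigl(\cJ(H)+\|Y\|_2^2-2\Re(S,\partial_\xi Y)\bigr)+O(s^3).
\]
Maximality gives the claim.
\end{proof}

\begin{lemma}\label{lem:jac}
For the field \eqref{eq:xi} we have $\cJ(H)=\|H\|_2^2$, provided that either $y=1$, or $y$ is a polynomial in $\cE$ and $a_j=0$ for $j<4$.
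\end{lemma}

\begin{proof}
With $X=\zeta V^*$, we have
\[
dH(Y)=-XY-YX^*+\Lambda Y,\qquad(dH+i\ad H)(Y)=-YX-X^*Y+\Lambda Y,
\]
where $\Lambda$ collects the derivatives of the letters in $\zeta$ and $\zeta^*$.
Up to contraction of indices, each term has the form $Y\mapsto aYbSc$ or the adjoint form.
By freeness, the product of two terms of opposite forms has trace zero.
For two terms of the first form, the trace is a contraction of $E(a_1a_2)E(c_2b_1)E(b_2c_1)$.
The adjoint forms contribute the complex conjugate.

Call the column spin of $b$ minus that of $c$ the \emph{excess} of a term.
Two terms contribute only if their excesses add up to zero.
The right multiplications $\mathsf R_X$ and $\mathsf R_{X^*}$ have excess $1$ and $-1$.
Counting letters from the outside, let $\Lambda_i$ be the derivative of the $i$-th letter of the left word of $\zeta$.
Let $\Lambda_i'$ be the term of $\zeta^*$ that is adjoint to the derivative of the $i$-th letter of the right word.
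Their excesses are $2-i$ and $-i$.
Derivatives of $y$ have excess at most $2-j\le-2$.
In $\Lambda_3$, the word $a$ has column spin $2$, so this term does not contribute either. We are left with
\begin{equation}\label{eq:J}
\tfrac12\cJ(H)=\Re\Sp\bigl((\Lambda_1-\mathsf R_X)(\Lambda_1'-\mathsf R_{X^*})+\Lambda_1'\Lambda_1+\Lambda_2^2\bigr).
\end{equation}
No projection stands between $Y$ and the outer letters of $\Theta Z_j$, so $\Lambda_1=\mathsf R_X$ and $\Lambda_1'=\mathsf R_{X^*}$.
In $\Lambda_2^2$, the expectation $E(c_2b_1)$ joins the last row of the right word of $Z_j$ to the open row of $Z_j$.
This puts a cap on the projection in $\tilde\ell_j$, so $\Sp\Lambda_2^2=0$.
\end{proof}

\subsection{A priori estimates}
From now on, constants may depend on a fixed positive lower bound for $\beta$.

\begin{lemma}\label{lem:apriori}
\begin{enumerate}
\item $\beta\tr A^2=\rho$, $\|A\|_4^2\le C/\beta$, $\|\bE A\|_2^2\le Cq/\beta$, and $\beta\eps\ge c$.
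\item One can take $\alpha=C/\beta$.
\item If $y$ is a continuous function of $\cE$, then $w_j,w_j'\ge1-Cq^2(1+j/\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $dG(Y)=i\bar VV^*Y-\overline{iYV}\,V^*$.
So $\Sp dA=\rho$, $\|dA\|_2\le2$ and $\|dA\|\le2\delta$.
Apply \eqref{eq:SD} to $A$, $A^3$ and $\bE A$, noting that $\Sp\bE=q^2$.
Next take $S$ imaginary, $y=1$, $(a_j)=(1,0,\dots)$, and $Y$ a multiple of $F$ in \eqref{eq:CR}.
This gives $2+8\beta\ge2/\eps$.

(2) Let $x=\bE(A^2)$ and $m_n=\tr x^n$, and apply \eqref{eq:SD} to $H=x^nA+Ax^n$.
The derivatives of the explicit factors $A$ contribute at most $Cm_n$, by the Cauchy--Schwarz inequality and $\bE(\bar V\bar V^*)=1$.
The derivative of $x^n$ contributes $\Sp(TPT^*dA)$.
Here $Tu=Au+uA$ and $Pu=\sum_i x^iux^{n-1-i}$ act on $(0,0)$-tensors, and $T^*T\le2(\mathsf L_x+\mathsf R_x)$.
So this term is at most $C\delta q^2\sum_im_im_{n-i}$.
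Thus $\beta m_{n+1}\le C\sum_{i\le n}m_im_{n-i}$, and comparison with the Catalan numbers gives $\|x\|\le C/\beta$.
The mirror treats $A'$.

(3) We may assume that $y$ is a polynomial in $\cE$.
Take $a_j=1$ for $4\le j\le n$ and $a_j=0$ otherwise.
Then $\|\xi^-\|_2\le C$ and $\cJ(H)\le2n$, so \eqref{eq:CR} gives $\tr(QH^2)\le C(1+n/\beta)$.
As long as $w_n,w_n'\ge1/2$, formula \eqref{eq:pot} and Lemma \ref{lem:words} yield $\sum_{j\le n}(g_j+g_j')\le C(1+n/\beta)$.
Hence $\sum_{j\le n}(k_j+k_j')\le Cq^2(1+n/\beta)$.
Induction proves the claim until this bound exceeds $1/2$, after which the claim is trivial.
\end{proof}

For the rest of Sections \ref{sec:model} and \ref{sec:second} we take $y=1$.
We cut off all sequences $(a_j)$ at $j=\beta\log^2N$.
Since $\rho^j\le e^{-cj/\beta}$, the effect of this cutoff is smaller than any power of $q$.
Part (3) of the lemma says that, for a positive function $x$ of $\cE$,
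\begin{equation}\label{eq:loss}
0\le\tr x-d_j^{-1}\langle W_j,xW_j\rangle\le Cq^2(1+j/\beta)\tr x\le Cq\tr x.
\end{equation}

\begin{proposition}\label{prop:first}
We have $\beta=\frac{2\rho}{1-\rho^2}(1+O(q))$ and $\|\cE-2\eps\|_1\le Cq^{1/4}\eps$.
For every $\kappa\ge1$, we can write $G=G_1+G_2$ with $\|G_1\|\le\kappa\sqrt\eps$ and $\|G_2\|_2^2\le C(\kappa^{-1}+\sqrt q)\eps$.
\end{proposition}

\begin{proof}
Take $a_j=\rho^j$ and $\bar S=\pm S$.
By Section \ref{sec:JW}, Lemma \ref{lem:jac} and \eqref{eq:loss},
\[
\cJ(H)\le\frac2{1-\rho^2},\quad\tfrac12\|\xi^-\|_2^2\le1\mp1+\frac{1-\rho}{1+\rho}+Cq,\quad\tr(QH^2)\ge\frac2{1+\rho}-Cq.
\]
Let $Y$ run over the multiples of $V\pm\bar V$ in \eqref{eq:CR}. We get
\begin{equation}\label{eq:CR2}
\mathfrak b(H)\ge\frac{2(\Re(S,\xi))^2}{1\pm\rho}.
\end{equation}
Here $(S,\xi)=\pm1$, so $\frac2{1-\rho^2}\mp\beta+Cq\beta\ge\frac2{1\pm\rho}$.
The two signs give the first claim.

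Now let $S$ be imaginary. Then \eqref{eq:CR} is an equality up to $Cq\beta$ at $Y=-F/\eps$.
Expanding around this point shows that, for all $Y$,
\begin{equation}\label{eq:stein}
\Re(F,Y)=-\eps\Re(S,\partial_\xi Y)+O(\sqrt{q\eps}\,\|Y\|_2).
\end{equation}
By approximation, $Y$ may involve resolvents.
Note that $\partial_\xi F=\xi^-$ is bounded in $\|\cdot\|_2$, and that its component of spin zero is $-2S$.

Take $Y=xF$ with $x=(\cE+2\eps)^{-1}$.
As $\bE(x^{1/2}FF^*x^{1/2})\le1$, we have $\|\partial_\xi x\|_2\le C\eps^{-3/2}$.
Also $\|\bE(SF^*)\|_2=q\sqrt{2\eps}$.
So \eqref{eq:stein} gives $\tr(ux)=O(\sqrt q)$, where $u=\cE-2\eps$.
Since $\tr u=0$ and $u^2x=u-4\eps ux$, we get $\tr(u^2x)\le C\sqrt q\,\eps$.
The Cauchy--Schwarz inequality gives the second claim.

Finally take $Y=F(1+F^*F/\kappa^2\eps)^{-1}$.
Its derivative with respect to $F$ differs from the identity by $O(1/\kappa)$ in Hilbert--Schmidt norm.
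So $(F,F-Y)\le C(\kappa^{-1}+\sqrt q)\eps$.
The last claim follows by cutting the singular values of $G$ at $\kappa\sqrt\eps$.
\end{proof}

\section{The Free Energy to Second Order}\label{sec:second}

Define $r\in(0,1)$ by $\beta=2r/(1-r^2)$.
Proposition \ref{prop:first} says that $\rho$ is close to $r$.
We now find the difference.

\subsection{Bounded temperature}

\begin{proposition}\label{prop:bounded}
Uniformly for $\beta$ in a compact subset of $(0,\infty)$,
\[
\beta(\rho-r)=2q^2\frac{r^4(1+r^4)}{(1+r^2)^2}+o(q^2).
\]
Moreover, $|\rho-r|\le Cq^2$ uniformly for $\beta$ near $0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a recursion.}
Put $\mathsf M_X\xi=XV^*\xi+\xi V^*X$ and $y_n=\Re(V,\Theta^nY)$.
We regard derivatives as complex linear operators on matrices.
Then $d(\Theta^nY)=\Theta^ndY+\sum_{m<n}\Theta^m\mathsf M_{\Theta^{n-m}Y}$.
Apply \eqref{eq:SD} to $\xi=(1+R)\Theta^nY$, and use $\Theta\bar V=-V$ and $\Sp\mathsf M_X=2(V,X)$.
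For $n\ge1$, we obtain
\begin{equation}\label{eq:rec}
\beta(y_{n+1}-y_{n-1})-2y_n=2E_n,\qquad E_n=\Re\Sp\Bigl(\Theta^ndY+\sum_{0<m<n}\Theta^m\mathsf M_{\Theta^{n-m}Y}\Bigr).
\end{equation}
The $y_n$ are bounded, so summation gives
\begin{equation}\label{eq:summed}
-\beta(y_{n+1}+ry_n)=2\sum_{i\ge1}r^iE_{n+i}\qquad(n\ge0).
\end{equation}
Taking $Y=V$ and $n=0$, and setting $\Xi=\sum_{j\ge1}r^j\Theta^jV$, we get
\begin{equation}\label{eq:exact}
\beta(\rho-r)=2\sum_{m\ge1}r^m\Re\Sp\bigl(\Theta^m(1+\mathsf M_\Xi)\bigr).
\end{equation}

\emph{Step 2: bounds on the traces.}
Let $\omega_m(X)=\Sp(\Theta^m\mathsf L_{XV^*})$.
The other half of $\mathsf M_X$ is its mirror image, and $\Sp\Theta^m=\omega_m(V)$.
Write $\Theta^mS=Z_m+\sum_{j<m}\Theta^{m-1-j}(\Theta Z_j-Z_{j+1})$, and regard fields as operators in $S$.
The term $Z_m$ does not contribute to $\omega_m$, since its right word has spin $m$.
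By Lemma \ref{lem:fields}, each other term has Hilbert--Schmidt norm $O(q)$.
Its trace norm is $O(q^2)$, because $S\mapsto hV$ and $S\mapsto Vh'$ have normalized rank at most $q^2$. Hence
\begin{equation}\label{eq:omega}
|\omega_m(X)|\le Cm\min\bigl(q\|X\|_2,\ q^2\|X\|\bigr).
\end{equation}
On the other hand, let $P_X=E(X\ot V^{\ot(m-1)})$, an operator on $\TL(0,m)$ of norm at most $\|X\|_2$.
Let $P'$ be $P_V$ with the order of the strands reversed, and let $\varrho$ be the rotation by one strand.
Evaluating the trace on a circular $S$ gives
\begin{equation}\label{eq:wein}
\omega_m(X)=(-1)^mq^2\sum_{\pi,\sigma}\langle\pi,P_X\sigma\rangle\langle\varrho\pi,P'\varrho^{-1}\sigma\rangle,
\end{equation}
where $\pi,\sigma$ run over a real orthonormal basis.
So $|\omega_m(X)|\le2^mq^2\|X\|_2$.
Together with \eqref{eq:exact}, this proves the assertion near $\beta=0$.
We now let $\beta$ vary in a compact set, on which constants may depend.

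\emph{Step 3: truncation of $\Xi$.}
Put $\mathcal N=\|dY\|_1+q\|Y\|_2$.
By \eqref{eq:summed} and \eqref{eq:omega}, we have $|y_{n+1}+ry_n|\le C(1+n^2)\mathcal N$ for $n\ge0$.
Replacing $Y$ by $\bar Y$ replaces $y_n$ by $-y_{1-n}$.
Combining the two bounds gives $|y_n|\le C(1+n^2)\mathcal N$ for all $n\in\mathbb Z$, so $|\Re(\Xi,Y)|\le C\mathcal N$.

Fix a small $\gamma>0$ and put $u(x)=\min(1,|x|/\delta^\gamma)^{2/\gamma}$.
Let $Y$ be obtained by applying $x\mapsto xu(x)$ to the singular values of $\Xi$.
This choice is allowed, by smoothing and polynomial approximation.
Put $\mathcal I=(\Xi,Y)=\tr(|\Xi|^2u(|\Xi|))\ge\|Y\|_2^2$.
The divided differences of $xu(x)$ are at most $C_\gamma(u(x)+u(x'))$, and $d\Xi=(1-r\Theta)^{-1}(r\Theta+\mathsf M_\Xi)$.
The singular value inequality for products therefore gives
\[
\mathcal I\le C_\gamma\tr\bigl((1+|\Xi|)u(|\Xi|)\bigr)+Cq\sqrt{\mathcal I}\le\tfrac12\mathcal I+C'_\gamma q^2+Cq\sqrt{\mathcal I}.
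\]
So $\Xi=\Xi_1+\Xi_2$ with $\|\Xi_1\|\le\delta^\gamma$ and $\|\Xi_2\|_2\le C_\gamma q$.
By \eqref{eq:omega}, $|\omega_m(\Xi)|\le C_\gamma mq^{2-\gamma}$.

\emph{Step 4: the main term.}
The normalized noncrossing pairings are orthonormal up to $O(q)$.
For two of them, we claim that
\[
\langle\pi,P_X\sigma\rangle=\delta_{\pi\sigma}\rho^{m/2-1}(\bar V,X)+O(mq^{1/8}\|X\|).
\]
This is exact for $m=2$.
For $m\ge4$, rotate the word so that its last two letters are copies of $V$ that are paired by $\pi$.
If $\sigma$ does not pair them, then $\sqrt q\,t^*(V\ot V)$ applied to the last two strands of $\sigma$ has norm $q$, and the coefficient is at most $q\|X\|$.
Otherwise these letters produce the factor $\bE(VV^t)=1-\bE G^*$.
By Lemma \ref{lem:apriori} and Proposition \ref{prop:first}, this factor is $\rho+O(q^{1/8})$ in $\|\cdot\|_2$.
The claim follows by induction.

Let $\gamma_m$ be the number of noncrossing pairings fixed by $\varrho^2$.
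It is $1$ for $m=2$, it is $2$ for even $m\ge4$, and it is $0$ for odd $m$.
For $\gamma\leq1/16$ and $X\in\{V,\Xi\}$, formula \eqref{eq:wein} and Step 3 give
\[
\omega_m(X)=q^2\gamma_m\rho^{m-1}(\bar V,X)+O(C_\gamma C^mq^{2+1/16}).
\]
Use this in \eqref{eq:exact} for $m\le c\log N$.
If $\gamma$ is small enough, Step 3 shows that the remaining terms add up to $o(q^2)$.
By \eqref{eq:summed} and \eqref{eq:omega}, $\Re(V,\Theta^nV)=(-r)^n+O(n^2q)$.
So $\Re(\bar V,\Xi)=-r^3/(1+r^2)+O(q)$. Therefore
\[
\beta(\rho-r)=2q^2\,\frac{1-r^2}{1+r^2}\sum_m\gamma_mr^{2m}+o(q^2),
\]
which is the stated formula.
\end{proof}

\subsection{Low temperature}
In this subsection $\beta$ is large.
We write $\theta$ for any bound of the form $C(\beta^{-c}+q^c)$, and $\approx$ for equality up to $\theta\sqrt{\eps d_j}$ in the norm $|\cdot|$.

Take $\kappa=\min(\beta,\delta)^{1/4}$ in Proposition \ref{prop:first}.
Together with Lemma \ref{lem:apriori}, that proposition gives
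\begin{equation}\label{eq:small}
\|G_1\|\le\theta,\qquad\|G_2\|_2^2+\|\bE G\|_2^2\le\theta\eps,\qquad|\Re\tr G^2|=|2\eps-2\rho/\beta|\le\theta\eps.
\end{equation}
Let $f\in\TL$ be a projection, and let $X=fX$ with $\|X\|\le2$.
Treating $G_1$ by its norm and $G_2$ by \eqref{eq:flat}, we see that
\begin{equation}\label{eq:UI}
|X|^2\le C(q+\eps)\Tr f\quad\Longrightarrow\quad|GX|^2+|G^*X|^2\le\theta\eps\Tr f.
\end{equation}

\begin{lemma}\label{lem:cubic}
We have $\tr(Q_+G^*G)\le\theta\eps$.
\end{lemma}

\begin{proof}
We have $G^*G\le2Q^2+2A^2$ and $\tr(Q_+A^2)\le C\sqrt\eps/\beta$.
With $x=(Q-1)_+$, \eqref{eq:small} gives $\|x\|_2^2\le\theta\eps$ and $\tr Q_+^3\le\theta\eps+C\tr(Qx^2)$.
Let $S$ be circular, so that $s=\sqrt2\Im(SV^*)$ is blockwise semicircular and free from $Q$.
After smoothing $x$, take $H=xs+sx$.
Then $\tr(QH^2)\ge\tr(Qx^2)$ and $\|\xi^-\|_2^2\le\theta\eps$.
The divided differences of $(\,\cdot-1)_+$ are bounded, and they vanish unless one of the arguments exceeds $1$.
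So
\[
\cJ(H)\le C(\|dH\|_2^2+\|H\|_2^2)\le C\tr\bigl(1_{Q>1}(1+GG^*)\bigr)+C\eps\le C\eps.
\]
Now $\mathfrak b(H)\ge0$ gives $\tr(Qx^2)\le\theta\eps$.
\end{proof}

\begin{lemma}\label{lem:sharp}
Let $\hat W=W_{j+1}+\frac12K_j$ and $\hat b_j=\langle\hat W,Q\hat W\rangle/d_{j+1}$.
Then both $b_j$ and $\hat b_j$ are at least $\eps w_j+\frac12k_j-q^2\theta\eps(1+j/\beta)$.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial.
Applying \eqref{eq:loss} to $(\cE-2\eps)_\pm$ gives $g_j\ge2\eps w_j-q^2\theta\eps(1+j/\beta)$.
The bracket in \eqref{eq:recb} is at least $-Cq\eps$, since $|G^*W_j|^2\le2\eps d_j$.
By \eqref{eq:recJ} with $Y=\bar V$,
\begin{equation}\label{eq:Jmain}
J_j=t^*(F\ot W_j)p+O(q\sqrt{\eps d_j}),
\end{equation}
so $\langle K_j,GT_j\rangle=d_{j+1}(k_j+O(q^3\eps))$.
By \eqref{eq:UI}, $|\langle K_j,QK_j\rangle|\le\theta\eps d_{j-1}$.
Moreover,
\[
d_{j+1}\hat b_j=d_{j+1}b_j-\tfrac12\Re\langle K_j,(G+G^*)T_j\rangle+\tfrac14\langle K_j,QK_j\rangle.
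\]
It therefore suffices to prove that
\[
\Re\langle J_j,t^*(G^*V\ot W_j)\rangle\le\theta\eps d_j\qquad\text{and}\qquad\Re\langle I_j,GT_jt\rangle\le\theta\eps d_j.
\]

For the first inequality, we can drop $p$ in \eqref{eq:Jmain}.
Indeed, by \eqref{eq:wenzl} the error is at most $\sqrt{2q}\,|t^*(F\ot W_j)t|$.
By \eqref{eq:UI}, $t^*(F\ot W_j)\approx t^*(F\ot T_{j-1})$, and $t^*(F\ot T_{j-1})t=-\delta\,\bE(G^*)W_{j-1}$ is small by \eqref{eq:small}.
By \eqref{eq:rules}, the inner product becomes $\Tr(\bar F(G^*V)^tW_jW_j^*)$.
Applying \eqref{eq:UI} to $(p_j-W_jW_j^*)^{1/2}$, we can replace $W_jW_j^*$ by $p_j$.
The real part is then $d_j\Re\tr G^2$, and \eqref{eq:small} applies.

For the second inequality, let $Z=-(G^*-\bE G^*)t\ot W_{j-1}$.
Its rows lie in $p_2\ot p_{j-1}$, and $\Tr(p_2\ot p_{j-1}-p)\le2d_{j-1}$.
So $|(1-p)Z|^2\le Cq^2\eps d_j$ by Schur's lemma, and \eqref{eq:recI} gives $I_j=Z+O(q\sqrt{\eps d_j})$.
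Since $\|Q\|\le2\delta$, Lemma \ref{lem:cubic} and \eqref{eq:small} imply that $\langle I_j,Q_+I_j\rangle\le\theta\eps d_j$.
Now write $T_jt=I_j+X$.
By \eqref{eq:recI}, $|X-t\ot W_{j-1}|^2\le C(q^2+\eps)d_j$.
Apply \eqref{eq:UI} to $\sqrt q$ times this difference, with $\Tr f\le2d_{j-1}$, to get $GX\approx Gt\ot W_{j-1}$.
Thus, up to $\theta\eps d_j$,
\[
\Re\langle I_j,GX\rangle=-\delta\Re\langle W_{j-1},\bE(G^2)W_{j-1}\rangle=-d_j\Re\tr G^2,
\]
where the last step uses \eqref{eq:loss}. Again \eqref{eq:small} applies.
\end{proof}

\begin{proposition}\label{prop:low}
We have $\beta=\frac{2\rho}{1-\rho^2}\bigl(1-q^2+O(q^2\theta)\bigr)$.
\end{proposition}

\begin{proof}
We remove half of the error terms $e_j$ from the test field.
Let $j_0$ be a large absolute constant, and put
\[
a_j=\rho^j/w_j,\qquad e=\sum_{j\ge j_0}a_je_j,\qquad\zeta=\sum a_j\Theta Z_j-\tfrac12e,\qquad\xi=iHV=(1+R)\zeta.
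\]
Here $w_j=w_j'$ and $\|e\|_2^2\le2\sum a_j^2w_jk_j\le Cq^2$.
The column spins of the terms of $\zeta V^*$ are the same as before.
So \eqref{eq:J} and the first equality in \eqref{eq:pot} remain valid.
By \eqref{eq:bracket} and Lemma \ref{lem:sharp},
\begin{equation}\label{eq:pot2}
\tr(QH^2)\ge\frac2{1+\rho}+\frac12\|e\|_2^2-q^2\theta.
\end{equation}

\emph{The Jacobian.}
For $j\ge j_0$, the $j$-th term of $\zeta$ is $a_j$ times the average of $[T_jp,pT_j']$ and $[pT_jp,pT_j'p]$.
In the traces in \eqref{eq:J}, the operator $\Lambda_1$ can be replaced by $\mathsf R_{\zeta^\flat V^*}$.
Here $\zeta^\flat$ is obtained by replacing the projection on the rows of $T_j$ by its normalized partial trace over the first strand.
This partial trace is $d_{j+1}/(\delta d_j)=1-q^2+O(q^4)$ times $p_j$.
Likewise, $\Lambda_1'$ becomes right multiplication by $V\zeta^{\sharp*}$, where $\zeta^\sharp$ is the mirror image of $\zeta^\flat$.
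By \eqref{eq:bracket},
\[
(\zeta^\sharp,\zeta^\flat)+(\zeta^\sharp-\zeta,\zeta^\flat-\zeta)=\frac{1-q^2+O(q^2\theta)}{1-\rho^2}.
\]
In $\Sp\Lambda_2^2$, only terms with the same $j\ge j_0$ interact.
By the orthogonality relations, each such term is a row diagram times a column diagram.
The column diagram is $\langle\tilde\ell_j,\tilde\ell_j'\rangle$, which is smaller than its Cauchy--Schwarz bound by a factor $d_j$.
Bounding the row diagram by Cauchy--Schwarz costs a fixed power of $\delta$, for the boundedly many strands that have to be bent.
So the term is $O(a_j^2\delta^C/d_j)$, and these terms add up to $O(q^2)$ if $j_0$ is large. Thus
\begin{equation}\label{eq:J2}
\cJ(H)=\frac{2(1-q^2+O(q^2\theta))}{1-\rho^2}.
\end{equation}

\emph{Real $S$.}
Put $f=\Theta^{-1}e$ and $f_j=\Theta^{-1}e_j$.
Apart from the $e_j$ with $j<j_0$, which have square norm $O(q^2\eps)$, we have $\xi^-=(\eta+\frac12e+\frac12f)^-$.
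The formula $\Theta^{-1}X=-(t^*\ot1)(\bar V\ot X\ot\bar V)(1\ot t)$ shows that the left word of $f_j=Z_j-\Theta^{-1}[W_{j+1},W'_{j+1}]$ has spins $(j,j)$ or $(j,j+2)$.
Its right word has spins $(j,j)$ or $(j+2,j)$.
The component with all spins equal to $j$ is built on $\tilde\ell_j$ and $\tilde\ell_j'$, as $Z_j$ is.
Comparing spins, we find that $f\perp\bar e$, and that $f$ meets $e$ only in the terms $[K_j,K_j']$, which have norm $O(q^2\eps)$.
Furthermore $(Z_j,f_j)=\|e_j\|_2^2$, and the inner products of $f_j$ with $\bar f_j$, $\bar Z_j$ and $z_{j-1}^-$ are $O(\|f_j\|_2/d_j)$.
Since $w_{j+1}(a_j-a_{j+1})=\rho^j\eps(1+O(q^2))$, Lemma \ref{lem:fields} gives
\[
\tfrac12\|\xi^-\|_2^2\le\frac{1-\rho}{1+\rho}+\frac12\|e\|_2^2+q^2\theta.
\]
With \eqref{eq:pot2}, this gives $\mathfrak e(H)\le-1+q^2\theta$.
We still have $(S,\xi)=1$.
So \eqref{eq:CR2} and \eqref{eq:J2} yield $\beta\le(2\rho-2q^2+q^2\theta)/(1-\rho^2)$.

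\emph{Imaginary $S$.}
Now $z_0^-$ is no longer negligible, and we correct it too.
Let $h=\bE(VS^t)$ and $h'=\bE(S^tV)$.
Both have $\|\cdot\|_2$-norm $q$ and operator norm $O(q)$, and $h'=-h^*+O(q\sqrt\eps)$ in $\|\cdot\|_2$.
Add to $\xi$ the tangent field $\xi_1=i(\Im h)V+iV\Im h'$, for which $(S,\xi_1)=q^2$.
By \eqref{eq:z0}, $(\xi_1-z_0)^-=-2((\Re h)V-V\Re h)+O(q\theta)$, which has square norm $4q^2(1+O(\theta))$. Hence
\[
\tfrac12\|-2S+(\xi_1-z_0)^-\|_2^2=2-2q^2+O(q^2\theta).
\]
The other contributions to $\|\xi^-\|_2^2$ are as in the real case.

By the spins, $\xi_1$ interacts in $\tr(QH^2)$ only with itself and with the terms $j\le1$.
For these terms $Z_j=\Theta^jS+O(q)$.
We have $\|Q\xi_1\|_2\le Cq\sqrt\eps$, and the projections of $Q\Theta^iS$ and $QR\Theta^iS$ onto matrices of the form $xV$ or $Vx$ have norm $O(q\sqrt\eps)$.
So $\tr(QH^2)$ changes by $O(q^2\sqrt\eps)$.
In $\cJ$, the argument of Lemma \ref{lem:jac} and its mirror image show that $\xi_1$ interacts only with itself and with the term $j=0$.
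The derivatives of $h$ and $h'$ are bounded and have normalized rank at most $q^2$, so $\cJ$ changes by $O(q^2)$.
Thus \eqref{eq:CR2} reads
\[
\frac{2(1-q^2)}{1-\rho^2}+\beta(1-2q^2+q^2\theta)\ge\frac{2(1-q^2)^2}{1-\rho}.
\]
This is the required lower bound for $\beta$.
\end{proof}

\begin{theorem}\label{thm:pressure}
Fix $n\ge2$ and let $\beta=N^n$.
Then every maximizer satisfies $\beta\eps=1-q^2+o(q^2)$, and
\[
\cP(\beta)=\frac12\log\frac2\beta-\frac12+q^2\Bigl(\frac12\log\frac\beta4-\frac14\Bigr)+o(q^2).
\]
\end{theorem}

\begin{proof}
The first claim follows from Proposition \ref{prop:low}.
That proposition also gives $\beta(\rho-r)=q^2(1+O(\theta))$ for all large $\beta$.
So the formula of Proposition \ref{prop:bounded} holds there with error $q^2\theta$.
Integrate $\cP'=-(1-r)/2+(\rho-r)/2$, splitting the interval at a large constant $\beta_1$.
The total error is $o(q^2)+Cq^2(\beta_1^{-c}+q^c\log\beta)$, and $\beta_1$ is arbitrary.
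The main terms are
\[
\frac12\log(1-r^2)-\frac\beta2(1-r)+q^2\int_0^r\frac{x^3(1+x^4)}{1-x^4}\,dx.
\]
The integral equals $-\frac12\log(1-r^4)-\frac14r^4$, and $1-r=\beta^{-1}+O(\beta^{-2})$.
\end{proof}

\section{Correcting Approximate Connections}\label{sec:round}

The microstates of a maximizer have a small but fixed defect.
To use them as microstates of the quantum group factor, we must remove the defect without changing the size of the matrices.
In this section $M$ is an ultraproduct of the matrix algebras from Section \ref{sec:pre}.

\begin{proposition}\label{prop:round}
There is an absolute constant $c_0>0$ with the following property.
If $V_0$ is a planar unitary matrix over $M$ with $\eps(V_0)\le N^{-1/c_0}$, then there is a planar connection $U$ over $M$ with $\|U-V_0\|_2\le\eps(V_0)^{c_0}$.
\end{proposition}

\begin{proof}
Write $\eps(V_0)=\lambda^{1.01}$.
Let $V$ minimize $\eps(V)+\lambda\|V-V_0\|_2^2$ among the unitary matrices over $M$ for which $(V_0,V)$ is planar.
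A minimizer exists by a diagonal argument, and $\|V-V_0\|_2^2\le\lambda^{0.01}$.
We show that $\eps=\eps(V)\le\eps(V_0)/2$.
The proposition then follows by iteration.
Suppose on the contrary that $\eps>\lambda^{1.01}/2$.

The algebra $M$ contains free copies of $S$.
By \eqref{eq:taylor}, minimality gives $\|A\|\le\lambda$, so we can take $\alpha=\lambda^2$.
It also gives
\begin{equation}\label{eq:locmin}
\mathfrak e(H)+\lambda\|H\|_2^2\ge0
\end{equation}
for all tangent fields.

\emph{Step 1: the defect is small in operator norm.}
Choose a function $y$ of $\cE$ with $g_0\ge\|\cE\|/2$.
Take $S$ real and $a_j=(1-j\sqrt\lambda)_+$.
By \eqref{eq:pot}, \eqref{eq:kin}, \eqref{eq:locmin} and Lemmas \ref{lem:words} and \ref{lem:fields},
\[
\sum a_j^2(g_jw_j'+w_jg_j')\le C\sqrt\lambda+Cq^2\|\cE\|+Cq\sum a_j^2(u_jw_j'+w_ju_j').
\]
The sequences $a_j,w_j,w_j'$ decrease, so the last sum can be absorbed on the left, up to $O(\lambda)$.
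Keeping only the term $j=0$ gives $\|\cE\|\le C\sqrt\lambda$.
By the Pimsner--Popa inequality, $\|F\|\le\vartheta:=\lambda^{1/5}$.

From now on $y=1$ and $S$ is circular. We fix
\[
l=\lceil\lambda^{-1/2+1/400}\rceil,\qquad n=\lceil\lambda^{-1/50}\rceil,\qquad s=\lambda^{-1/20},\qquad\sigma=s\|Q\|_2.
\]
Note that $\eps\le\|Q\|_2^2\le2\eps$.
If $c_0$ is small, then $n/s$, $n\sqrt\vartheta$, $sn^2\vartheta$, $s^2\vartheta$ and $l\sqrt\lambda$ are all at most $q^2$.
Let $\zeta=\sum a_jZ_j$, where $(a_j)$ is a tent function on $[l,3l]$ with $\sum a_j^2=1$.
Then $\|(1-\Theta)\zeta\|_2\le C/l$.
Put $V_s=e^{isQ}V$ and $\cQ X=QX+XQ'$.
The operator attached to $V_s$ is $\Theta_s=e^{is\cQ}\Theta$.
We estimate $\|\Theta_s^n\zeta-\Theta^n\zeta\|_2$ in two ways.

\emph{Step 2: an upper bound.}
Apply \eqref{eq:locmin} to $\xi=(1+R)X$. It says that the form
\[
\mathfrak h(X)=\|(1-\Theta)X\|_2^2-(X,\cQ X)+2\lambda\|X\|_2^2
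\]
is positive on fields $X$ that are complex linear in $S$.
By \eqref{eq:pot}, $\mathfrak h(\Theta\zeta)\le C/l^2$.
The Cauchy--Schwarz inequality for $\mathfrak h$ gives
\[
|(X,\cQ\Theta\zeta)|\le Cl^{-1}\bigl(\|(1-\Theta)X\|_2+\sqrt\vartheta\,\|X\|_2\bigr).
\]
So both $\cQ\Theta\zeta$ and $\sum_{a<n}\Theta^a\cQ\Theta\zeta$ have norm $O(1/l)$.
Expand $\Theta_s^n-\Theta^n=\sum_{a<n}\Theta_s^a(e^{is\cQ}-1)\Theta^{n-a}$ and use $\|\cQ\|\le2\vartheta$. We obtain
\begin{equation}\label{eq:upper}
\|\Theta_s^n\zeta-\Theta^n\zeta\|_2\le C(1+sn^2\vartheta)s/l\le Cs/l.
\end{equation}

\emph{Step 3: a lower bound.}
Since $iQV=iF+AV$ and $iF$ is real, we have $\|V_s^-\|_2\le C\sqrt\eps$.
Fix $j\in[l,3l]$.
For $j\le i\le j+n$, define $W_i^s,T_i^s,K_i^s,Z_i^s$ as before, but use $V_s$ for all letters except the $j$ closest to $S$.
The recursion \eqref{eq:recJ} holds with mixed letters, and it gives
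\[
|K_i^s|\le Cq(2^{j-i}\sigma+\sqrt\eps)\sqrt{d_{i+1}}.
\]
Therefore $\|\Theta_s^nZ_j-Z_{j+n}^s\|_2\le Cq\sigma$, and the same holds for $s=0$.
These remainders are orthogonal for values of $j$ that are more than $2n$ apart.
So their total contribution to $\Theta_s^n\zeta-\Theta^n\zeta$ is $O(q\sigma\sqrt n)$.

Let $\Delta_i=W_i^s-W_i$.
In the following computation, inner products of tensors with $i$ strands are divided by $d_i$.
We have $|\Delta_i|\le Cn\sigma$, and
\[
\Delta_{i+1}+(K_i^s-K_i)=(V\ot\Delta_i)p+isQT_ip+O(sn\vartheta\sigma).
\]
The two terms on the left are orthogonal.
With $\nu_i=\langle isQT_ip,V\ot\Delta_i\rangle$, it follows that
\[
|\Delta_{i+1}|^2=|\Delta_i|^2+s^2|QT_ip|^2+2\Re\nu_i+O(q^2\sigma^2).
\]
Apply the mirror image of Lemma \ref{lem:words} with $y^2$ proportional to $\bE(Q^2)$.
Since $Q^2\le N\bE(Q^2)$ and $\|\cE\|\le C\sqrt\lambda$, we get $|QW_{i+1}|^2\ge(1-Cl\sqrt\lambda)\|Q\|_2^2$.
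Hence $s^2|QT_ip|^2\ge\sigma^2/2$.

In $\nu_i$ we may replace $T_ip$ by $pT_i$, and $Q$ by $G^*$, at a cost $O(q^2\sigma^2)$.
Then we apply \eqref{eq:ward} to $X=\Delta_i$.
The terms containing $\bE G$ or $GG^*$ contribute $O(sn\vartheta\sqrt\eps\,\sigma)$. Thus
\[
|\nu_i|\le Cq^2\bigl(|\langle sQW_i,\Delta_i\rangle|+\sigma^2\bigr)\le Cq^2(|\nu_{i-1}|+\sigma^2).
\]
As $\nu_j=0$, we get $|\nu_i|\le Cq^2\sigma^2$, and so $|\Delta_{j+n}|^2\ge n\sigma^2/3$.
At each step, $\langle W_i,\Delta_i\rangle$ changes by $isb_i+O(sn\vartheta\sigma)$, where $|b_i|\le C\eps$.
So it stays $O(\sigma)$.
Hence $W_{j+n}^s$ has distance at least $c\sigma\sqrt n$ from the multiples of $W_{j+n}$.
The mirror words have norms close to $1$, so the orthogonality relations give $\|Z_{j+n}^s-Z_{j+n}\|_2\ge c\sigma\sqrt n$.
These differences are orthogonal for distinct $j$. We conclude that
\[
\|\Theta_s^n\zeta-\Theta^n\zeta\|_2\ge(c-Cq)\sigma\sqrt n.
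\]
Comparing with \eqref{eq:upper} gives $\eps\le C/(nl^2)\le C\lambda^{1.015}$, a contradiction.
\end{proof}

\section{Counting Microstates}\label{sec:count}

We now work in $\bU_k$.
Call $U\in\bU_k$ \emph{good} if its law lies in a neighbourhood of the law in Proposition \ref{prop:haar}.
This neighbourhood is taken small, and $k$ large, after all other parameters have been fixed.

\subsection{Local geometry}
On the tangent space at $V$ we have $\frac12\|\xi^-\|_2^2=(\xi,\Delta_V\xi)$, where $\Delta_V=1-\Re\Theta$.
For the planar connection $U$, formula \eqref{eq:wein} gives $\Sp\Theta^m=q^2\gamma_m$ for $m\geq1$.
So the spectral measure of $\Theta$ is
\[
\mu=q^2(\delta_1+\delta_{-1})+(1-4q^2\cos^2\phi)\frac{d\phi}{2\pi},
\]
compare \cite{BV}. The Fourier series of $\log(1-\cos\phi)$ gives
\begin{equation}\label{eq:det}
\mathcal L(\eta):=\int\log(1-\cos\phi+\eta)\,d\mu=-\log2+q^2(\log8\eta+1)+O(\sqrt\eta).
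\end{equation}
On $(0,0)$-tensors, $\|xU-Ux\|_2^2=2\langle x,(1-\Phi)x\rangle$ with $\Phi x=\bE(U^*xU)$.
The $m$-th normalized moment of $\Phi$ is $q^m\dim\TL(0,m)$.
So the spectral measure of $\Phi$ is supported in $[-2q,2q]$.

The metric $D\|\cdot\|_2^2$ restricts to $m\Tr(H^2)$ on a block $U(m)$ of $\bU_k$.
The total volume of $\bU_k$ in this metric is $(2\pi)^{D/2}e^{3D/4+o(D)}$.
An ellipsoid $\{(\xi,T\xi)\le1\}$ in a tangent space therefore has normalized volume
\begin{equation}\label{eq:ell}
\exp\bigl(D(-\tfrac14-\tfrac12\Sp\log T+o(1))\bigr).
\end{equation}
The exponential map does not increase volume.
When $\|H\|$ is small, its Jacobian is at least $\exp(-CD\|H\|_2^2)$.
The same facts, and the next lemma, hold for $\bG_k$ with $q^2D$ in place of $D$.

\begin{lemma}\label{lem:lin}
Let $V_0\in\bU_k$ and let $r$ be small.
There is a set of at most $\exp(CDr\log(1/r))$ matrices $Z$ with the following property.
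If $\|V-V_0\|_2\le r$ and $V=e^{iH}V_0$ with $\|H\|\le\pi$, then $V=V_0+iHV_0+Z+O(r^{3/2})$ in $\|\cdot\|_2$ for one of these $Z$.
\end{lemma}

\begin{proof}
We have $\|H\|_2\le2r$.
On the spectral subspace where $|H|\le\sqrt r$, the operator $e^{iH}-1-iH$ has $\|\cdot\|_2$-norm $O(r^{3/2})$.
The rest of it is bounded and has normalized rank at most $4r$.
Such matrices have an $r^2$-net of the stated size.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\kappa$ be small, and let $\Omega\subset\bU_k$ be a $\bG_k$-invariant set of points within $\kappa^2$ of good points.
\begin{enumerate}
\item For $V\in\Omega$ and $\eta\le\kappa$, we have $\Sp\log(\Delta_V+\eta)\ge\mathcal L(\eta)-C\kappa^{1/4}\log(1/\eta)$.
\item If $r\le\kappa^2$ and $\|V^-\|_2\le r^{3/2}$ on $\Omega$, then $\cK_{r^{9/8}}(\Omega)\le\cK_r(\Omega)\exp(CD\sqrt\kappa\log(1/r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators attached to $V$ are within $C\kappa^2$, in Hilbert--Schmidt norm, of those attached to a good point.
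So for $x\ge\kappa$, the operator $\Delta_V$ has at most $(q^2+C\sqrt x)D$ eigenvalues below $x$.
Also $\Sp\log(\Delta_V+\kappa)=\mathcal L(\kappa)+O(\kappa)$.
Splitting the spectrum at $\sqrt\kappa$ gives (1).

The directions tangent to the $\bG_k$-orbit of $V$ contain a subspace of dimension $(q^2-C\kappa)D$ on which $\Delta_V\le\kappa$.
This follows from the spectral gap of $\Phi$ and from $\|V^-\|_2\le C\kappa^2$.
Hence the compression of $\Delta_V$ to the normal space of the orbit has at most $C\sqrt\kappa D$ eigenvalues below $\kappa$.

For (2), cover $\Omega$ by the orbits of $\cK_r(\Omega)$ balls of radius $2r$ centred in $\Omega$.
Given a centre $V_0$, move each nearby point along its orbit so that it is closest to $V_0$.
Then $V-V_0$ is normal to the orbit of $V_0$.
Consider two such points with the same $Z$ in Lemma \ref{lem:lin}.
The difference $\xi$ of their tangent vectors is within $Cr^{3/2}$ of the normal space, and $\|\xi^-\|_2\le Cr^{3/2}$.
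Since $\kappa\ge\sqrt r$, the vector $\xi$ is within $Cr^{5/4}$ of a fixed subspace of dimension $C\sqrt\kappa D$.
A net in this subspace gives the claim.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{theorem}\label{thm:entropy}
We have $h(L^\infty(\Aut^+(B)))=N/2-\log N-1+o(1)$.
\end{theorem}

\begin{proof}
By \eqref{eq:hstar}, we must show that $h_*=\frac14-\frac12q^2(\log N+1)+o(q^2)$.
We take $\beta=N^n$ for a large fixed $n$.
For small $\eta$, put $s^2=q^2/(\beta\eta)$ and
\[
v=\Bigl(-\frac14-\frac12\log\beta-\frac12\mathcal L(\eta)\Bigr)-q^2\Bigl(\log\frac s{\sqrt2}-\frac14\Bigr).
\]
By \eqref{eq:ell}, the first bracket is the normalized log-volume of the ellipsoid defined by $\beta(\Delta_U+\eta)$.
The second is that of a ball of radius $s/\sqrt2$ in $\bG_k$.
If $\eta\le N^{-4}$, then \eqref{eq:det} gives
\[
v=-\frac14+\frac12\log\frac2\beta+q^2\Bigl(\frac12\log\frac{N\beta}4-\frac14\Bigr)+o(q^2).
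\]
In view of Theorem \ref{thm:pressure}, it suffices to prove that
\begin{equation}\label{eq:goal}
h_*+v=\cP(\beta)+\tfrac12(1-q^2)+o(q^2).
\end{equation}

\emph{Upper bound for $h_*$.}
Take $r=N^{-10}$ and $\eta=N^{-4}$.
Apply Lemma \ref{lem:cover}(2) to the good points at the scales $r,r^{9/8},\dots$, each time with $\kappa$ the square root of the scale.
This gives $h_*\le h_*(r)+Cr^{1/5}$.
Choose a maximal family of good points $U_i$ whose orbits are $r$-separated.

At $U_i$, take a Gaussian tangent vector $iHU_i$ with covariance $(D\beta(\Delta_{U_i}+\eta))^{-1}$.
We approximate the square root of this covariance arbitrarily well by a polynomial in $\Delta_{U_i}$.
By Gaussian comparison, $\|H\|\le C(\beta\eta)^{-1/2}$ with probability bounded below.
Also $\|H\|_2=s(1+o(1))$.
The limit law $\nu$ of $e^{iH}U_i$ is planar and does not depend on $i$.
Since $\mu(\{1\})=q^2$, it satisfies $\beta\eps(\nu)\le1-q^2+o(q^2)$.
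Let $\Omega_i$ be the set of typical values of $e^{iH}U_i$.
Up to $o(q^2)$, the number $D^{-1}\log\operatorname{vol}\Omega_i$ is at least the first bracket in $v$.

Let $V\in\Omega_i$. If $uVu^*\in\Omega_i$, then $\|uV-U_iu\|_2\le s(1+o(1))$.
Outside a subspace of dimension $o(k^2)$, the linear map $x\mapsto xV-U_ix$ has singular values at least $\sqrt2-Cq$.
So these $u$ lie in $e^{o(k^2)}$ balls of radius $s(1+o(1))/\sqrt2$.
By Lemma \ref{lem:lin} and \eqref{eq:ell} for $\bG_k$, their normalized log-volume is at most the second bracket in $v$, up to $o(1)$.
Fubini's theorem now gives $\operatorname{vol}(\bG_k\cdot\Omega_i)\ge\exp(D(v-o(q^2)))$.
The sets $\bG_k\cdot\Omega_i$ are disjoint and consist of microstates for $\nu$.
Hence $\chi(\nu)\ge h_*(r)+v-o(q^2)$, which is one half of \eqref{eq:goal}.

\emph{Lower bound for $h_*$.}
Let $\nu$ be a maximizer, and let $\Omega$ be its microstate space for a small neighbourhood.
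Put $\kappa=N^{-20}$.
If $n$ is large, Proposition \ref{prop:round} shows that every point of $\Omega$ is within $\kappa^2/2$ of a good point.
Indeed, a sequence of counterexamples would contradict that proposition in an ultraproduct.
Apply Lemma \ref{lem:cover}(2) a bounded number of times, from the scale $\kappa^2$ down to the scale $2\beta^{-1/3}$.
This covers $\Omega$ by the orbits of $\exp(D(h_*+o(q^2)))$ balls centred in $\Omega$, of radius $r_1=C\beta^{-3/8}$.

Fix a centre $V_0$, and choose $\eta$ so that $s=Nr_1$. Then $\eta\le\kappa$.
Let $\Omega_0$ consist of the points of $\Omega$ within $s$ of $V_0$.
Note that $s^{3/2}=o(q^2)\beta^{-1/2}$.
So for each $Z$ in Lemma \ref{lem:lin}, there are matrices $Z_1,Z_2$ such that the tangent vectors of the corresponding points of $\Omega_0$ satisfy
\[
\frac\beta2\|\xi^--Z_1\|_2^2+\frac{q^2}{s^2}\|\xi-Z_2\|_2^2\le\beta\eps(\nu)+q^2+o(q^2)=1+o(q^2).
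\]
The quadratic part of the left side is $\beta(\Delta_{V_0}+\eta)$.
By \eqref{eq:ell} and Lemma \ref{lem:cover}(1), $D^{-1}\log\operatorname{vol}\Omega_0$ is at most the first bracket in $v$, up to $o(q^2)$.

Let $V\in\Omega$ be within $r_1$ of $V_0$.
A typical self-adjoint $(0,0)$-tensor $x$ satisfies $\|xV-Vx\|_2=(\sqrt2+o(1))\|x\|_2$.
So $e^{ix}Ve^{-ix}\in\Omega_0$ for most $x$ in a ball of radius $s(1-o(1))/\sqrt2$.
By Fubini's theorem, the part of $\Omega$ assigned to $V_0$ has volume at most $\exp(D(v+o(q^2)))$.
Hence $\chi(\nu)\le h_*+v+o(q^2)$, which is the other half of \eqref{eq:goal}.
\end{proof}

\begin{corollary}\label{cor:noniso}
If $\dim B$ is large enough, then $L^\infty(\Aut^+(B))$ has trivial fundamental group, and it is not isomorphic to $L^\infty(\Aut^+(B'))$ for any $B'$ with $\dim B'\ne\dim B$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:entropy}, there is an $N_1$ such that the entropy is finite and positive in all dimensions at least $N_1$, and takes different values in different such dimensions.
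By \eqref{eq:amp}, the fundamental groups are then trivial.
There are only finitely many $B'$ of dimension less than $N_1$, and each of them can match at most one dimension $N\ge N_1$.
It remains to take $N_0$ larger than $N_1$ and than these finitely many dimensions.
\end{proof}

\begin{thebibliography}{BEHY}

\bibitem[Ban]{Ban} T. Banica, \emph{Symmetries of a generic coaction}, Math. Ann. \textbf{314} (1999), 763--780.

\bibitem[Bra]{Bra} M. Brannan, \emph{Reduced operator algebras of trace-preserving quantum automorphism groups}, Doc. Math. \textbf{18} (2013), 1349--1402.

\bibitem[BEHY]{BEHY} M. Brannan, F. Elzinga, S. J. Harris and M. Yamashita, \emph{Crossed product equivalence of quantum automorphism groups of finite dimensional C$^*$-algebras}, arXiv preprint (2022).

\bibitem[BV]{BV} M. Brannan and R. Vergnioux, \emph{Orthogonal free quantum group factors are strongly $1$-bounded}, Adv. Math. \textbf{329} (2018), 133--156.

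\bibitem[DFY]{DFY} K. De Commer, A. Freslon and M. Yamashita, \emph{CCAP for universal discrete quantum groups}, Comm. Math. Phys. \textbf{331} (2014), 677--701.

\bibitem[DV]{DV} A. De Rijdt and N. Vander Vennet, \emph{Actions of monoidally equivalent compact quantum groups and applications to probabilistic boundaries}, Ann. Inst. Fourier \textbf{60} (2010), 169--216.

\bibitem[EK]{EK} D. E. Evans and Y. Kawahigashi, \emph{Quantum symmetries on operator algebras}, Oxford University Press, 1998.

\bibitem[GJS]{GJS} A. Guionnet, V. F. R. Jones and D. Shlyakhtenko, \emph{Random matrices, free probability, planar algebras and subfactors}, Quanta of Maths, Clay Math. Proc. \textbf{11} (2010), 201--239.

\bibitem[Hay]{Hay} B. Hayes, \emph{$1$-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), no. 1, 57--137.

\bibitem[HJK]{HJK} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Property (T) and strong $1$-boundedness for von Neumann algebras}, arXiv:2107.03278.

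\bibitem[JLS]{JLS} D. Jekel, W. Li and D. Shlyakhtenko, \emph{Tracial smooth functions of non-commuting variables and the free Wasserstein manifold}, arXiv:2101.06572.

\bibitem[Ju1]{Jun1} K. Jung, \emph{Strongly $1$-bounded von Neumann algebras}, Geom. Funct. Anal. \textbf{17} (2007), 1180--1200.

\bibitem[Ju2]{Jun2} K. Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, arXiv:1602.04726.

\bibitem[OAI]{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.

\bibitem[Ver]{Ver} R. Vergnioux, \emph{Orientation of quantum Cayley trees and applications}, J. Reine Angew. Math. \textbf{580} (2005), 101--138.

\bibitem[Vo1]{Voi1} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. \textbf{118} (1994), 411--440.

\bibitem[Vo2]{Voi2} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Int. Math. Res. Not. (1998), no. 1, 41--63.

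\bibitem[Vgt]{Vgt} C. Voigt, \emph{On the structure of quantum automorphism groups}, J. Reine Angew. Math. \textbf{732} (2017), 255--273.

\bibitem[Wan]{Wan} S. Wang, \emph{Quantum symmetry groups of finite spaces}, Comm. Math. Phys. \textbf{195} (1998), 195--211.

\bibitem[Wen]{Wen} H. Wenzl, \emph{On sequences of projections}, C. R. Math. Rep. Acad. Sci. Canada \textbf{9} (1987), 5--9.

\end{thebibliography}
\end{document}
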